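# Type I blow-up for the energy-critical heat equation: all solutions when n ≥ 7, and all nonnegative solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite-time blow-up for $u_t=\Delta u+|u|^{4/(n-2)}u$ on $\mathbb R^n$ is of type I for every bounded initial datum when $n\ge7$, and for every nonnegative bounded datum when $n\ge3$. No symmetry, decay or energy bound is assumed. Together with known results, this determines the pairs $(n,p)$ for which the Cauchy problem for the Fujita equation admits type II blow-up, both for general and for nonnegative data.

## 1. Introduction

Let $n\ge3$, $p>1$, $p_S=\frac{n+2}{n-2}$, and consider
$$u_t=\Delta u+|u|^{p-1}u\quad\text{in }\mathbb R^n\times(0,T),\qquad u(0)=u_0\in L^\infty(\mathbb R^n).\tag{1.1}$$
Blow-up at $T<\infty$ is of *type I* if $(T-t)^{1/(p-1)}\|u(t)\|_\infty$ stays bounded, and of *type II* otherwise. The basic question is when type II blow-up can occur. The following is known.

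- For $p<p_S$ it never occurs (Giga–Kohn [9], Giga–Matsui–Sasayama [10]).
- For $p>p_S$ there are many examples. Del Pino, Lai, Musso, Wei and Zhou [3], followed by [6], concentrate a critical bubble along a shrinking sphere. Quittner and Souplet [17] give nonnegative examples, blowing up at spatial infinity, for every $p>p_S$.
- For $p=p_S$ and $3\le n\le6$, sign-changing examples were predicted in [7] and constructed in [4, 5, 11, 18].

Two cases remained, both with $p=p_S$.

**General data, $n\ge7$.** Type II blow-up was expected not to occur; see the introduction of [3]. Wang and Wei [21] proved this for $u_0\ge0$. For sign-changing solutions it was known near the ground state (Collot–Merle–Raphaël [2]), for radial solutions bounded in $\dot H^1$ (Kim–Merle [12]), and for non-colliding ground-state bubbles (Kim–Merle [13]).

**Nonnegative data, $3\le n\le6$.** This is stated as an open question in [21]. Type II blow-up had been excluded for radial solutions [7, 14].

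We settle both cases.

**Theorem 1.1.** *Let $p=p_S$ and $u_0\in L^\infty(\mathbb R^n)$. Assume that*

*(a) $n\ge7$, or (b) $n\ge3$ and $u_0\ge0$.*

*If the solution of (1.1) exists on $[0,T)$, where $T<\infty$ and $T^{(n-2)/4}\|u_0\|_\infty\le M$, then*
$$\|u(t)\|_\infty\le C(n,M)\,(T-t)^{-\frac{n-2}4}\qquad(0<t<T).$$
*In particular, every finite-time blow-up is of type I.*

Here $T$ need not be the maximal existence time $T_{\max}$. Combining the theorem with the results listed above gives a complete classification.

**Corollary 1.2.** *All blow-up solutions of (1.1) are of type I if and only if $p<p_S$, or $p=p_S$ and $n\ge7$. All nonnegative blow-up solutions are of type I if and only if $p\le p_S$.*

**Corollary 1.3.** *Let $p=p_S$. On each of the classes (a) and (b), the map $u_0\mapsto T_{\max}\in(0,\infty]$ is continuous in the $L^\infty$ norm. If $T_{\max}<\infty$, then $\|u(t)\|_{L^{2n/(n-2)}}\to\infty$ as $t\to T_{\max}$. In particular, solutions bounded in $\dot H^1$ are global.*

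*Proof.* Lower semicontinuity of $T_{\max}$ is standard. Suppose $u_{0,k}\to u_0$ and $T_{\max}(u_{0,k})\ge T>T_{\max}(u_0)$. Theorem 1.1 bounds the solutions $u_k$, and hence $u$, uniformly on $[0,T_{\max}(u_0))$, which is impossible. The second claim follows from the theorem of Mizoguchi and Souplet [15] that type I blow-up forces $\|u(t)\|_{L^{n(p-1)/2}}\to\infty$. ∎

**Method.** Neither proof needs a decomposition of the solution into bubbles.

For (a), we show that a localization of $\int|x|^2|\nabla u|^2$ is almost conserved, so a cluster of bubbles cannot shrink. The use of a weighted energy identity together with neck estimates is inspired by Waldron's work on Yang–Mills flow [20]. A formal conservation law of this kind for the ODE system of ground-state bubbles is noted in [13].

For (b), we follow one bubble $W_{\lambda,\xi}$ and prove an almost-monotonicity formula for a weighted integral of $\sqrt{u/W_{\lambda,\xi}}$. As in Moser's treatment of supersolutions, the concave power produces a good gradient term. That positivity gives the interactions a favourable sign goes back to Schoen's work on the Yamabe problem, and is central in [21].

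We treat only the whole space.

## 2. Preliminaries

From now on
$$m=\frac{n-2}2,\qquad p=p_S=1+\frac2m,\qquad e(u)=\frac12|\nabla u|^2-\frac mn|u|^{p+1}.$$
A *solution on $(t_0,T)$* is a classical solution on $\mathbb R^n\times(t_0,T)$ that is bounded on compact time intervals. Then $\nabla u$, $\nabla^2u$ and $u_t$ are also bounded on such intervals.

A *frame* is a triple $P=(\lambda,\xi,t_1)$ with $\lambda>0$. It defines the rescaled solution
$$u_P(x,t)=\lambda^mu(\xi+\lambda x,\,t_1+\lambda^2t).$$

### 2.1. The Giga–Kohn energy

For $a\in\mathbb R^n$ and finite $\tau\le T$, put
$$w(y,s)=w_{a,\tau}(y,s)=(\tau-t)^{m/2}u(a+y\sqrt{\tau-t},\,t),\qquad s=-\log(\tau-t).$$
Then
$$w_s=\Delta w-\tfrac12y\cdot\nabla w-\tfrac m2w+|w|^{p-1}w,\qquad u_t^2\,dx\,dt=\big(w_s+\tfrac12y\cdot\nabla w+\tfrac m2w\big)^2dy\,ds.\tag{2.1}$$
Write $\langle f\rangle=\int f\,e^{-|y|^2/4}dy$ and
$$E_{a,\tau}(t)=\big\langle e(w)+\tfrac m4w^2\big\rangle=\int\Big(e(u)+\frac{mu^2}{4(\tau-t)}\Big)e^{-\frac{|x-a|^2}{4(\tau-t)}}dx.$$
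The identities of Giga and Kohn [8, 9] are
$$\frac{dE}{ds}=-\langle w_s^2\rangle,\qquad \frac12\frac d{ds}\langle w^2\rangle=-2E+\frac2n\langle|w|^{p+1}\rangle.\tag{2.2}$$
They imply
$$\langle w^2\rangle^{(p+1)/2}\le CE,\tag{2.3}$$
since otherwise Jensen's inequality would make $\langle w^2\rangle$ blow up at a finite $s$.

The *entropy* of $u$ is the supremum of $E_{a,\tau}(t)$ over $a$ and $t_0<t<\tau\le T$. It is invariant under changes of frame. If $T<\infty$, monotonicity shows that it is finite once an initial time interval is discarded.

If the entropy is at most $\Lambda$, then (2.2) and (2.3) give
$$\langle w^2\rangle(s)+\int_s^{s+1}\langle w_s^2+|\nabla w|^2+|w|^{p+1}\rangle\le C(\Lambda).$$
Taking $\tau=t+2r^2\le T$, we obtain
$$r^{-2}\int_{B_r(a)}u(t)^2+\int_t^{t+r^2}\!\!\int_{B_r(a)}\Big(u_t^2+\frac{|\nabla u|^2+|u|^{p+1}}{r^2}\Big)\le C(\Lambda).\tag{2.4}$$

The next lemma is the usual doubling argument; compare [16].

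**Lemma 2.1.** *Let $u_k$ be solutions on $(t_k-\delta,t_k+\delta)$, with $\delta>0$ fixed and $|u_k(x_k,t_k)|\to\infty$. There are frames $P_k=(\lambda_k,x_k',t_k')$ with $\lambda_k+|x_k'-x_k|+|t_k'-t_k|\to0$ such that a subsequence of $(u_k)_{P_k}$ converges in $C^{2,1}_{\rm loc}(\mathbb R^{n+1})$ to a solution $U$ with $|U|\le2$ and $|U(0,0)|=1$.*

*Proof.* Let $N_k=|u_k(x_k,t_k)|^{1/(2m)}$ and start at $(x_k,t_k)$. Put $\lambda=|u_k|^{-1/m}$ at the current point. If $|u_k|$ is more than twice as large at some point within parabolic distance $N_k\lambda$, move there and repeat. The total displacement is $O(1/N_k)$, so the process stops, because $u_k$ is bounded on compact time intervals. Rescale at the final point and apply parabolic estimates. ∎

**Lemma 2.2.** *Let $u_k$ be solutions on $(-2,1)$ with entropy at most $\Lambda$, and let $\Omega\subset\mathbb R^n$ be open and connected. Suppose $\int_{-1}^0\int_K|\nabla u_k|^2\to0$ for every compact $K\subset\Omega$. Then a subsequence of $u_k(\cdot,0)$ converges locally uniformly in $\Omega$ to a constant.*

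*Proof.* By parabolic estimates, it suffices to bound $u_k$ on compact subsets of $\Omega\times[-\frac12,0]$. Suppose this fails. Lemma 2.1 and (2.3) give, along a subsequence, $(x_k,t_k)\to(x_0,t_0)\in\Omega\times[-\frac12,0]$ and $\tau_k=t_k+\lambda_k^2\to t_0$ with $E_{x_k,\tau_k}(t_k)\ge c>0$. By monotonicity, for small fixed $r$ and large $k$,
$$c\le r^{-2}\int_{t_0-2r^2}^{t_0-r^2}\!\int\big(|\nabla u_k|^2+mr^{-2}u_k^2\big)e^{-|x-x_k|^2/(12r^2)}dx\,dt.$$

Fix a ball $B\Subset\Omega$ centred at $x_0$. By (2.4), its exterior contributes at most $Cr^{-4}e^{-c'/r^2}$. In $B$ the gradient term tends to zero. By Poincaré's inequality, $u_k$ minus its mean over $B$ tends to zero in $L^2(B\times(-1,0))$, and these means are bounded by (2.4). Thus $B$ contributes at most $Cr^{n-2}+o(1)$. This is a contradiction for small $r$. ∎

### 2.2. Behaviour at one point

Let $u$ be a solution on $(0,T)$, $T<\infty$, with finite entropy, and let $w=w_{0,T}$.

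**Lemma 2.3.**

1. *$\int_s^{s+1}\langle w_s^2+|y|^2|\nabla w|^2\rangle\to0$ as $s\to\infty$.*
2. *There is $C_*$ such that, for each $r\in(0,1)$, we have $|w(y,s)|\le C_*$ on $r\le|y|\le1$ for all large $s$.*
3. *If $t_k\to T$, $r_k=o(\sqrt{T-t_k})$ and $0<\omega<1$, then the integral of $u_t^2$ over $B_{r_k}\times\{\omega\le\frac{T-t}{T-t_k}\le\omega^{-1}\}$ tends to zero.*

*Proof.* By (2.2) and (2.3), $\int^\infty\langle w_s^2\rangle\,ds<\infty$. Put $G=|w|^{p+1}-\frac m2w^2-|\nabla w|^2$. Integration by parts gives
$$\langle w_sw\rangle=\langle G\rangle,\qquad \langle w_s|y|^2w\rangle=\big\langle|y|^2G+(n-\tfrac12|y|^2)w^2\big\rangle,$$
$$\langle w_s\,y\cdot\nabla w\rangle=\big\langle(n-\tfrac12|y|^2)(e(w)+\tfrac m4w^2)-|\nabla w|^2\big\rangle.$$
These combine to the parabolic form of the Pohozaev identity of [8]:
$$\langle|y|^2|\nabla w|^2\rangle=\big\langle w_s\,(m|y|^2w-2nm\,w-2n\,y\cdot\nabla w)\big\rangle.$$
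Integrating $w^2\operatorname{div}(|y|^2y\,e^{-|y|^2/4})$ by parts gives $\langle|y|^4w^2\rangle\le C\langle w^2+|y|^2|\nabla w|^2\rangle$. Hence
$$\langle|y|^2|\nabla w|^2\rangle\le C\big(\langle w_s^2\rangle+\langle w_s^2\rangle^{1/2}\big),$$
which proves (1).

For (2), apply Lemma 2.2 in the frames $(\sqrt{T-t_k},0,t_k)$, for any $t_k\to T$, with $\Omega=\mathbb R^n\setminus\{0\}$. The limiting constants are uniformly bounded by (2.3).

Part (3) follows from (2.1), part (1), and the bound $\int_{B_r}w^2\le Cr^2$ for $r\le\frac12$, which is contained in (2.4). ∎

The core of the paper is the following statement, proved in Sections 4 and 5.

**Proposition 2.4.** *If $n\ge7$ or $u\ge0$, then $w$ is bounded on $B_1\times[s_0,\infty)$ for large $s_0$.*

## 3. Proposition 2.4 implies Theorem 1.1

Let $S=\pi n(n-2)\big(\Gamma(\frac n2)/\Gamma(n)\big)^{2/n}$ be the sharp Sobolev constant of Aubin and Talenti. Set
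$$E_{\rm ode}=\max_{c\in\mathbb R}\big\langle\tfrac m4c^2-\tfrac mn|c|^{p+1}\big\rangle=\tfrac1n\big(\pi(n-2)\big)^{n/2},\qquad E_{\rm bub}=\tfrac1nS^{n/2}.$$
Since $\Gamma'(x)/\Gamma(x)<\log x$, we have $\Gamma(n)/\Gamma(\frac n2)<n^{n/2}$. Therefore $E_{\rm ode}<E_{\rm bub}$.

In the setting of Proposition 2.4, $\nabla w$ is bounded on $B_{1/2}$ for large $s$. Lemma 2.3(1) then gives $\int_s^{s+1}\langle|\nabla w|^2\rangle\to0$, and so
$$\lim_{t\to T}E_{0,T}(t)\le E_{\rm ode}<E_{\rm bub}.\tag{3.1}$$

Below we use that time averages of $E_{a,\tau}$ pass to $C^{2,1}_{\rm loc}$ limits of solutions with bounded entropy. This holds because (2.4) controls the Gaussian tails.

**Lemma 3.1.** *A bounded solution $U$ on $(-\infty,\infty)$ with entropy less than $E_{\rm bub}$ vanishes identically.*

*Proof.* Letting $r\to\infty$ in (2.4) shows that $U_t\in L^2(\mathbb R^{n+1})$.

Suppose $|t_j|^{m/2}|U(x_j,t_j)|\to\infty$ for some $t_j\to-\infty$. Apply Lemma 2.1 in the frames $(\sqrt{|t_j|},x_j,t_j)$. The limit $V\ne0$ is stationary and has entropy less than $E_{\rm bub}$. By (2.4), $\nabla V\in L^2$ and $V\in L^{p+1}$. The equation and Sobolev's inequality give $\int|\nabla V|^2=\int|V|^{p+1}\ge S^{n/2}$. Then
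$$\liminf_{\tau\to\infty}E^V_{0,\tau}(0)\ge\int e(V)\ge E_{\rm bub},$$
a contradiction.

Thus $|U|\le C|t|^{-m/2}$ for $t<0$. Fix $(a,\tau)$. Every limit of $U_{(r,a,\tau)}$ on $\{t<0\}$, as $r\to\infty$, is stationary and bounded by $C|t|^{-m/2}$, so it is zero. Hence $E_{a,\tau}(t)\to0$ as $t\to-\infty$. Monotonicity and (2.3) give $U=0$. ∎

*Proof of Theorem 1.1.* Rescale so that $T=1$. Let $\mathcal S$ be the family of solutions on $[0,1)$ with $\|u_0\|_\infty\le M$, required to be nonnegative if $n\le6$. Let $T^*\in(0,1]$ be the supremum of those $t'<1$ for which $\mathcal S$ is uniformly bounded on $[0,t']$. The entropies of its members on $(T^*/2,1)$ are uniformly bounded.

If the theorem fails, then, whether or not $T^*=1$, there are $u_k\in\mathcal S$, points $x_k$ and times $t_k\to T^*$ with
$$(1-t_k)^{m/2}|u_k(x_k,t_k)|\to\infty.$$
Translate so that $x_k=0$. A subsequence converges locally to a solution $u$ on $(0,T^*)$. By (3.1), there is $t'<T^*$ with $E':=E^u_{0,T^*}(t')<E_{\rm bub}$. By dominated convergence,
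$$E^{u_k}_{a_k,\tau_k}(t')\to E'\quad\text{whenever }(a_k,\tau_k)\to(0,T^*).\tag{3.2}$$

Choose $\ell_k=o(\sqrt{1-t_k})$ with $\ell_k^m|u_k(0,t_k)|\to\infty$, and apply Lemma 2.1 in the frames $(\ell_k,0,t_k)$. This gives a nonzero bounded solution $U$ on $(-\infty,\infty)$. Each fixed centre $(a,\tau)$ for $U$ corresponds to centres $(a_k,\tau_k)\to(0,T^*)$ with $\tau_k<1$. Monotonicity and (3.2) show that $U$ has entropy at most $E'$. This contradicts Lemma 3.1. ∎

## 4. Proof of Proposition 2.4 for n ≥ 7

Here $m\ge\frac52$. Fix $\eta=\frac1{10}$ and define $\varepsilon>0$ by $p\varepsilon^{p-1}=\eta$.

**Lemma 4.1 (neck estimate).** *Suppose a solution satisfies $|u|\le\varepsilon|x|^{-m}$ on $\{b\le|x|\le L\}\times[t_1-2L^2,t_2]$. Then on $\{2b\le|x|\le L/2\}\times[t_1,t_2]$,*
$$|u|+|x||\nabla u|+|x|^2|u_t|\le C(n)\,|x|^{-m}\Big[\Big(\frac b{|x|}\Big)^{m-\eta}+\Big(\frac{|x|}L\Big)^{m-\eta}\Big].$$

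*Proof.* The function $|u|$ is a subsolution of $\mathcal P=\partial_t-\Delta-\eta(n-2-\eta)|x|^{-2}$. This operator annihilates $|x|^{-\eta}$ and $|x|^{\eta-2m}$. With $t'=t-t_1+2L^2$ and $\gamma=\frac{m-\eta}2$, a direct computation gives
$$\mathcal P\big[|x|^{-\eta}(|x|^2+t')^{-\gamma}\big]\ge\gamma(n-3-2\eta)\,|x|^{-\eta}(|x|^2+t')^{-\gamma-1}\ge0.$$
The comparison principle yields
$$|u|\le\varepsilon\big[b^{m-\eta}|x|^{\eta-2m}+L^{\eta-m}|x|^{-\eta}+|x|^{-\eta}(|x|^2+t')^{-\gamma}\big].$$
For $t'\ge L^2$ the third term is at most the second. Scaled interior estimates give the derivative bounds. ∎

Choose $\delta\in(0,1)$ with $C_*\delta^m<\varepsilon$. Define the outer radius of concentration
$$\mu(s)=\sup\{|y|:\ |y|\le\delta,\ |y|^m|w(y,s)|\ge\varepsilon\},\qquad\sup\emptyset=0.$$
By Lemma 2.3(2), $\mu(s)\to0$.

It suffices to show that $\mu(s)=0$ for all large $s$. Indeed, Lemma 4.1 with $L=\delta$ and $b\to0$ then gives $|u_P|\le C|x|^{-\eta}$ on $B_{\delta/2}\times[-1,0]$, for $P=(\sqrt{T-t},0,t)$ and all $t$ near $T$. The potential $|u_P|^{p-1}$ is therefore bounded in $L^\infty_tL^n_x$. Local boundedness for linear parabolic equations bounds $w$ on $B_{\delta/4}$, and Lemma 2.3(2) covers the rest of $B_1$.

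Suppose, then, that $\mu(s)>0$ for arbitrarily large $s$.

**Step 1: selection of scales.** There are $s_k\to\infty$ such that $\mu_k:=\mu(s_k)>0$ and
$$\mu(s)\le2\mu_k\qquad\text{for all }s\ge s_k-\mu_k^\eta.$$
To find them, start at a large $s'$ with $\mu(s')>0$ and, while the condition fails, move to a time that violates it. Each move doubles $\mu$. The total backward displacement is thus at most $C\sup_{s\ge s'-1}\mu(s)^\eta<1$, and the process stops because $\mu$ is bounded.

Let $t_k=T-e^{-s_k}$ and let $u_k$ be $u$ in the frame $(\mu_k\sqrt{T-t_k},0,t_k)$. Then
$$\max_{|x|=1}|u_k(x,0)|\ge\varepsilon,\tag{4.1}$$
and, for $-\mu_k^{\eta-2}\le t<\mu_k^{-2}$,
$$|u_k|\le\varepsilon|x|^{-m}\quad\text{if}\quad2\sqrt{1-\mu_k^2t}<|x|\le\delta\mu_k^{-1}\sqrt{1-\mu_k^2t}.\tag{4.2}$$

Fix $\omega\in(0,\frac12)$ and put
$$L=\mu_k^{\eta-1},\qquad R=\sqrt L,\qquad\mathcal T=(1-\omega)\mu_k^{-2}.$$
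Below we write $u$ for $u_k$. Limits refer to $k\to\infty$ with $\omega$ fixed, and constants $C$ do not depend on $\omega$.

For large $k$, Lemma 4.1 with $b=3$ gives
$$|u|+|x||\nabla u|+|x|^2|u_t|\le C|x|^{2-n+\eta}\qquad(6\le|x|\le4R,\ -2\le t\le\mathcal T).\tag{4.3}$$
Since $(1-\eta)(m-\eta)\ge2.16>2$,
$$\mathcal T\,R^{2-n+2\eta}\to0.\tag{4.4}$$
By Lemma 2.3(3),
$$\int_{-2}^{\mathcal T}\!\int_{B_N}u_t^2\to0\qquad\text{for each fixed }N.\tag{4.5}$$

**Step 2: the weighted dissipation vanishes.** We claim that
$$\int_{-1}^{\mathcal T}\!\int_{B_{2R}}|x|^2u_t^2\to0.\tag{4.6}$$
Let $\zeta$ be a standard cutoff, supported in $\{6\le|x|\le4R\}$ and equal to $1$ on $\{7\le|x|\le2R\}$. Put $\psi=|x|^2\zeta$ and $v=u_t$. Since $v_t=\Delta v+p|u|^{p-1}v$,
$$\frac12\frac d{dt}\int\psi^2v^2=-\int|\nabla(\psi v)|^2+\int|\nabla\psi|^2v^2+p\int|u|^{p-1}\psi^2v^2.$$
Hardy's inequality gives $\int|\nabla(\psi v)|^2\ge m^2\int|x|^2\zeta^2v^2$. Where $\zeta=1$ we have $|\nabla\psi|^2=4|x|^2$, and on the support of $\zeta$ we have $p|u|^{p-1}\le|x|^{-2}$. Using $m^2-5\ge1$, and (4.3) in the outer transition region, we get
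$$\frac12\frac d{dt}\int\psi^2v^2+\int|x|^2\zeta^2v^2\le C\int_{B_7}v^2+CR^{2-n+2\eta}.$$

The function $|x|^{2-n+\eta}$ is square integrable at infinity, so (4.3) and (4.5) give $\int_{-2}^{-1}\int\psi^2v^2\to0$. Integrate the last inequality from a time in $[-2,-1]$ at which $\int\psi^2v^2\to0$. Then (4.4) and (4.5) give (4.6).

**Step 3: an almost conserved quantity.** Every solution satisfies
$$\partial_te(u)=\operatorname{div}(u_t\nabla u)-u_t^2,\qquad u_t(x\cdot\nabla u+mu)=\operatorname{div}\big[(x\cdot\nabla u+mu)\nabla u-x\,e(u)\big].$$
The second identity uses $p=p_S$. Together they give
$$\partial_t\big(|x|^2e(u)-mu^2\big)=-|x|^2u_t^2+\operatorname{div}\big[|x|^2u_t\nabla u-2(x\cdot\nabla u+mu)\nabla u+2x\,e(u)\big].\tag{4.7}$$
Multiplying the equation by $|x|^2u$ also gives
$$|x|^2e(u)-mu^2=\tfrac1n|x|^2|\nabla u|^2-\tfrac mn|x|^2uu_t+\tfrac mn\operatorname{div}\big(|x|^2u\nabla u-xu^2\big).\tag{4.8}$$

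Let $\chi$ be a standard cutoff, equal to $1$ on $B_R$ and supported in $B_{2R}$. Put
$$I(t)=\int\big(|x|^2e(u)-mu^2\big)\chi,\qquad Q(t)=\int|x|^2|\nabla u|^2\chi.$$
By (4.7) and (4.3), $|I'|\le\int_{B_{2R}}|x|^2u_t^2+CR^{2-n+2\eta}$. By (4.4) and (4.6), the oscillation of $I$ on $[-1,\mathcal T]$ tends to zero.

Next, $\int|x|^2u^2\chi\le C$. This follows from (2.4) on $B_6$ and from (4.3) outside, since $n>6+2\eta$. Thus (4.8) gives
$$\big|I-\tfrac1nQ\big|\le C\Big(\int_{B_{2R}}|x|^2u_t^2\Big)^{1/2}+CR^{4-n+2\eta}.$$
Averaging over unit time intervals, we conclude that
$$\int_{-1}^0Q\,dt=\int_{\mathcal T-1}^{\mathcal T}Q\,dt+o(1).\tag{4.9}$$

**Step 4: the contradiction.** By (4.2), for large $k$ Lemma 4.1 applies with $[t_1,t_2]=[\mathcal T-1,\mathcal T]$ and $b=3\sqrt\omega$. At these times,
$$\int_{2b\le|x|\le2R}|x|^2|\nabla u|^2\le Cb^2+CR^2(R/L)^{2(m-\eta)}=Cb^2+o(1).$$
By (2.4), $\int_{\mathcal T-1}^{\mathcal T}\int_{B_{2b}}|x|^2|\nabla u|^2\le Cb^2$. Hence (4.9) gives
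$$\limsup_{k\to\infty}\int_{-1}^0Q\,dt\le C\omega.$$
The left side does not depend on $\omega$, so it is zero. By Lemma 2.2, a subsequence of $u_k(\cdot,0)$ converges locally uniformly on $\mathbb R^n\setminus\{0\}$ to a constant. This is incompatible with (4.1) and with (4.2) on $|x|=3$. ∎

## 5. Proof of Proposition 2.4 for u ≥ 0

We may assume $u\not\equiv0$. Comparison with the heat equation gives $u\ge ce^{-C|x|^2}$ for $t$ near $T$. The Gaussian weights below have variance $O(T-t)$, so this bound justifies all differentiations and integrations by parts once $t$ is close to $T$.

### 5.1. Following one bubble

Let
$$W_{\lambda,\xi}=c_n\lambda^m(\lambda^2+|x-\xi|^2)^{-m},\qquad c_n=(n(n-2))^{m/2},\qquad W=W_{1,0}.$$
Call a sequence of frames $P_k=(\lambda_k,\xi_k,t_k)$ *small* if $t_k\to T$ and $\lambda_k+|\xi_k|=o(\sqrt{T-t_k})$.

**Lemma 5.1.** *If $P_k$ is small, then $\partial_tu_{P_k}\to0$ in $L^2_{\rm loc}(\mathbb R^{n+1})$. A subsequence of $u_{P_k}$ converges in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$ to $0$ or to some $W_{\lambda,\xi}$.*

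*Proof.* The first claim follows from Lemma 2.3(3). With (2.4) and Rellich's theorem, it gives convergence to a time-independent weak solution $0\le U\in H^1_{\rm loc}$ of $\Delta U+U^p=0$. Such solutions are classical [19], and are either $0$ or some $W_{\lambda,\xi}$ [1]. ∎

Let $K_0=x\cdot\nabla W+mW$ and $K_j=\partial_jW$ for $1\le j\le n$. Choose $Z_0,\dots,Z_n\in C_c^\infty(B_1)$ with $\int K_iZ_j=\delta_{ij}$. Consider the conditions
$$\|\phi-W\|_{L^2(B_1)}\le\varepsilon_0,\qquad\int(\phi-W)Z_j=0\quad(0\le j\le n).\tag{5.1}$$
Fix $\varepsilon_0$ so small that (5.1) has the following consequences.

- The differential at $(1,0)$ of $(\lambda,\xi)\mapsto\big(\int\lambda^m\phi(\xi+\lambda x)Z_j\,dx\big)_j$ is within $\frac12$ of the identity. Only $L^2$ closeness is needed, since derivatives can be moved onto $Z_j$.
- $\phi\ge c_0:=\frac12\min_{\bar B_1}W$ on at least half of $B_1$.
- If $\phi=W_{\lambda,\xi}$, then $\phi=W$.

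Fix $\delta_0\in(0,1)$ with $c_0\delta_0^{-m}>C_*$. A *bubble* is a frame $P=(\lambda,\xi,t)$ such that $t_*<t<T$, $\lambda+|\xi|\le\delta_0\sqrt{T-t}$, and $u_P(\cdot,0)$ satisfies (5.1). Here $t_*$ is close to $T$.

**Lemma 5.2.**

1. *Any sequence of bubbles with $t_k\to T$ is small, and $u_{P_k}\to W$ in the sense of Lemma 5.1.*
2. *Every bubble lies on a $C^1$ curve of bubbles $(\lambda(t),\xi(t),t)$, $t_*<t<T$, with*
$$|\dot\lambda|+|\dot\xi|\le C\|u_t(t)\|_{L^2(B_\lambda(\xi))}.\tag{5.2}$$
3. *If $P_k$ is small and $u_{P_k}(\cdot,0)\to W$ in $L^2_{\rm loc}$, then changing $\lambda_k,\xi_k$ by $o(\lambda_k)$ makes $P_k$ a bubble for large $k$.*

*Proof.* For a bubble, $w>C_*$ on half of the ball $(T-t)^{-1/2}B_\lambda(\xi)\subset B_1$. Lemma 2.3(2) gives smallness, and Lemma 5.1 with the choice of $\varepsilon_0$ identifies the limit. This proves (1).

By (1), the inequalities defining a bubble are strict if $t_*$ is close to $T$. The implicit function theorem gives a local curve, and differentiating the orthogonality conditions gives (5.2). Since $\lambda^m\|u(t)\|_\infty\ge c_0$, the set of bubbles over a compact subinterval of $(t_*,T)$ is compact. The curve therefore extends to all of $(t_*,T)$.

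Part (3) follows from the inverse function theorem. ∎

Call a bubble *$R$-clean* if $|u_P(\cdot,0)/W-1|\le1/R$ on $B_R$.

### 5.2. An almost-monotonicity formula

Along a curve of bubbles, and for a fixed $\tau\le T$, put
$$\sigma=\tau-t,\qquad q=\lambda^2+|x-\xi|^2,\qquad\theta=1-\frac{2\lambda^2}q,\qquad g=e^{-|x-\xi|^2/(4\sigma)},\qquad d\nu=q^{-2m}g\,dx,$$
$$h=\sqrt{u/W_{\lambda,\xi}},\qquad v=h-1,\qquad f=\sqrt h-1,\qquad\beta=\frac m2.$$
Define
$$Y=\int\theta v\,d\nu,\qquad A=A(\lambda,\sigma)=\int\theta^2d\nu,\qquad H=\int h\,d\nu,\qquad D=\int\Big(\frac{|\nabla h|^2}h+\frac{f^2}q\Big)d\nu.$$

Let $\mathcal L=q^{2m}\operatorname{div}(q^{-2m}\nabla\,\cdot\,)$. Direct computation gives
$$\frac{u_t}{W_{\lambda,\xi}}=\mathcal L(h^2)+W_{\lambda,\xi}^{p-1}(h^{2p}-h^2),\tag{5.3}$$
$$(p-1)W_{\lambda,\xi}^{p-1}=\frac{4n\lambda^2}{q^2},\qquad\mathcal L\theta+\frac{4n\lambda^2}{q^2}\theta=0.\tag{5.4}$$

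**Lemma 5.3.** *Given $\epsilon>0$, the following holds for all large $R$. At an $R$-clean bubble, normalized so that $\lambda=1$ and $\xi=0$,*
$$\|v\|_{H^1(B_3)}^2\le\epsilon\int_{B_R\setminus B_3}|\nabla h|^2q^{-2m}+R\int_{B_R}u_t^2.$$

*Proof.* Suppose this fails along $R_k\to\infty$, and put $z_k=(h_k^2-1)/\|v_k\|_{H^1(B_3)}$. Then $\|z_k\|_{H^1(B_3)}\to2$, and $\int_{B_{R_k}}|\nabla z_k|^2q^{-2m}$ is bounded. By (5.3) and (5.4), $\mathcal Lz_k+4nq^{-2}z_k\to0$ in $L^2_{\rm loc}$. Elliptic estimates give a subsequential $H^1_{\rm loc}$ limit $z\ne0$ with
$$\mathcal Lz+4nq^{-2}z=0,\qquad\int|\nabla z|^2q^{2-n}<\infty,\qquad\int zWZ_j=0.$$
Under stereographic projection, $z$ has finite Dirichlet energy and solves $\Delta_{\mathbb S^n}z+nz=0$ away from a point. A point has zero capacity, so $z$ is a first spherical harmonic. Equivalently, $zW\in\operatorname{span}(K_0,\dots,K_n)$. The orthogonality conditions force $z=0$, a contradiction. ∎

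**Proposition 5.4.** *Fix $R$ sufficiently large and put $d(t)=\|u_t(t)\|_{L^2(B_{R\lambda}(\xi))}$. Whenever the bubble is $R$-clean and $\sigma\ge R^2\lambda^2$,*
$$\dot Y+\beta\frac{\dot\lambda}\lambda(Y+A)\ge\frac{n-4}{2\sigma}Y+cD-C\Big(d^2+\frac{\lambda^2}{\sigma^2}\Big)H,\tag{5.5}$$
*where $c,C>0$ depend only on $n$ and $R$.*

*Proof.* By scaling and translation, assume $\lambda=1$ and $\xi=0$ at the time considered. Put
$$N(h)=\tfrac12(h^{2p-1}-h)-(p-1)(h-1).$$
By convexity $N\ge0$, and $N=O(v^2)$ near $h=1$. Equation (5.3) becomes
$$h_t+\beta\dot\lambda\,\theta h+m\,h\,\frac{\dot\xi\cdot x}q=\mathcal Lv+\frac{4n}{q^2}v+\frac{|\nabla h|^2}h+W^{p-1}N(h).$$
By (5.4),
$$\Big(-\partial_\sigma+\mathcal L+\frac{4n}{q^2}\Big)(\theta g)=\frac g\sigma\Big(\frac{n-4}2\,\theta-\frac{2m\theta}q-\frac{4|x|^2}{q^2}\Big).$$
Also $|\partial_\lambda(\theta q^{-2m})|\le Cq^{-2m-1}$ and $\int\theta^2h\,d\nu=Y+A+O\big(\int|v|q^{-1}d\nu\big)$. Differentiating $Y$ and integrating by parts therefore gives
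$$\dot Y+\beta\dot\lambda(Y+A)-\frac{n-4}{2\sigma}Y=\mathcal G+\dot\xi\cdot\int\theta\Big(\nabla h-\frac{mhx}q\Big)d\nu+O\Big(\big(|\dot\lambda|+\sigma^{-1}\big)\int\frac{|v|}q\,d\nu\Big),\tag{5.6}$$
where
$$\mathcal G=\int\theta\Big(\frac{|\nabla h|^2}h+W^{p-1}N(h)\Big)d\nu.$$

*The main term.* Put $X=\|v\|^2_{H^1(B_3)}$ and $D_0=\int_{|x|>3}h^{-1}|\nabla h|^2d\nu$. In this paragraph $C_0$ depends only on $n$. Since $\theta\ge\frac45$ outside $B_3$,
$$\mathcal G\ge\tfrac45D_0-C_0X.$$
Next,
$$-\operatorname{div}\big(xq^{-2m-1}g\big)\ge\Big(\frac{2(n-1)|x|^2}q-n\Big)q^{-2m-1}g,$$
and the bracket is at least $\frac12$ outside $B_3$. Multiplying by $f^2$ and integrating by parts gives the Hardy inequality $\int f^2q^{-1}d\nu\le C_0\int|\nabla f|^2d\nu+C_0X$. Since $|\nabla f|^2=|\nabla h|^2/(4h)$, we obtain $D\le C_0(D_0+X)$. Lemma 5.3 gives $X\le C_0\epsilon D_0+Rd^2$. For small $\epsilon$, it follows that
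$$\mathcal G\ge cD-Cd^2.$$

*The errors.* We have $H\ge c$ and $\int q^{-1}d\nu\le C$. Since $|v|=|f|(1+\sqrt h)$, the Cauchy–Schwarz inequality gives
$$\int\frac{|v|}q\,d\nu+\int|\nabla h|\,d\nu\le C\sqrt{DH}.$$
Write $\theta xq^{-2m-1}g=-\nabla\Psi$, with $\Psi$ radial and vanishing at infinity. Then $|\Psi|\le Cq^{-2m}g$, so
$$\Big|\int\theta h\,\frac xq\,d\nu\Big|=\Big|\int\Psi\nabla h\,dx\Big|\le C\sqrt{DH}.$$
By (5.2), the last two terms in (5.6) are bounded by $C(d+\sigma^{-1})\sqrt{DH}$. Young's inequality and $H\ge c$ give (5.5). ∎

### 5.3. Dimensions 3 and 4

Put $\mu=\lambda/\sqrt\sigma$, $\kappa=\mu^\beta\sigma^{(n-4)/2}$, and $a(\mu)=A(\mu,1)=\sigma^{(n-4)/2}A(\lambda,\sigma)$. Differentiation under the integral gives $|a'(r)|\le Cr^{3-n}$. We may therefore define the scale-invariant quantity
$$J=\kappa Y+\beta\int_0^\mu r^{\beta-1}a(r)\,dr=\kappa(Y+A)-\int_0^\mu r^\beta a'(r)\,dr.$$
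The last integral is $O(\kappa\lambda^{4-n})$.

Assume the hypotheses of Proposition 5.4. With constants independent of $R$,
$$|Y+A-H|\le\int\frac{2\lambda^2}q(h+1)\,d\nu\le C\lambda^{4-n}+2R^{-2}H,\qquad H\ge c\lambda^{4-n}\log R.$$
The lower bound comes from integrating over $B_{R\lambda}(\xi)$ and uses $n\le4$. Fix $R$ so large that both $Y+A$ and $J/\kappa$ lie between $H/2$ and $2H$.

The quantity $J$ is uniformly bounded. Indeed, with $\tilde w=w_{\xi,\tau}$,
$$\kappa H\le C\big\langle\tilde w^{1/2}|y|^{-3m}\big\rangle.$$
By (2.4), $\int_{B_r}\tilde w^2\le Cr^2$ for $r\le\frac12$. By Hölder's inequality, the dyadic annulus of radius $r$ contributes at most $Cr^{7/2-3n/4}$, which is summable. The region $|y|\ge\frac12$ is controlled by (2.3).

Differentiating the first formula for $J$ gives
$$\dot J=\kappa\Big[\dot Y-\frac{n-4}{2\sigma}Y+\beta\Big(\frac{\dot\lambda}\lambda+\frac1{2\sigma}\Big)(Y+A)\Big].$$
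Thus, under the hypotheses of Proposition 5.4,
$$0<J\le C,\qquad\dot J\ge c\kappa D+\Big(\frac c\sigma-Cd^2-\frac{C\lambda^2}{\sigma^2}\Big)J.\tag{5.7}$$

We first use (5.7) to exclude bubble towers.

**Lemma 5.5.** *If $n\le4$, every bubble at a time sufficiently close to $T$ is $R$-clean.*

*Proof.* Suppose $P_k$ are bubbles that are not $R$-clean, with $t_k\to T$. Say that $(\lambda',\xi',t')$ is *below* $(\lambda,\xi,t)$ if
$$\lambda'\le\lambda/2,\qquad|\xi'-\xi|\le2R\lambda,\qquad|t'-t|\le\lambda^2.$$
If a bubble below $P_k$ is not $R$-clean, replace $P_k$ by it and repeat. The times stay within $2\lambda_k^2=o(T-t_k)$ of $t_k$. On this compact interval the scales of bubbles are bounded below, so the process stops. We may thus assume that every bubble below $P_k$ is $R$-clean.

Work in the frame $P_k$, so that $u_k=u_{P_k}\to W$. If a subsequence were uniformly bounded near $\bar B_R\times\{0\}$, it would converge uniformly there, and those $P_k$ would eventually be $R$-clean. Hence, along a subsequence, $u_k$ tends to infinity at points converging to some $(x_0,0)$ with $|x_0|\le R$.

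Lemmas 2.1, 5.1 and 5.2(3) now give bubbles of $u_k$ whose parameters tend to $(0,x_0,0)$. Follow their curves. By (5.2) and Lemma 5.1, $\lambda(t)\to0$ and $\xi(t)\to x_0$ uniformly on $[\frac14,\frac12]$, and $\int_{1/4}^{1/2}d^2\,dt\to0$. These bubbles are below $P_k$, so they are $R$-clean. Applying (5.7) with $\tau=1$ gives
$$\int_{1/4}^{1/2}\!\int\lambda^\beta f^2q^{-2m-1}g\,dx\,dt\le C.$$

Along a subsequence, $\lambda^\beta f^2\to(W/c_n)^{1/2}|x-x_0|^m$ almost everywhere. By Fatou's lemma, $|x-x_0|^{-3m-2}$ is then locally integrable. This is false, since $3m+2>n$. ∎

Now suppose that $w$ is unbounded on $B_1\times[s_0,\infty)$. By Lemma 2.3(2), $w(y_k,s_k)\to\infty$ for some $y_k\to0$ and $s_k\to\infty$. Apply Lemma 2.1 in the frames $(\sqrt{T-t_k},0,t_k)$, where $t_k=T-e^{-s_k}$. Lemmas 5.1 and 5.2 then produce a curve of bubbles on $(t_*,T)$.

Take $\tau=T$. Along this curve $\lambda^2/\sigma\to0$, and the bubbles are eventually $R$-clean. By Lemma 2.3(3), $\int_t^{(t+T)/2}d^2\to0$ as $t\to T$. Therefore (5.7) gives
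$$\log J\big(\tfrac{t+T}2\big)-\log J(t)\ge c\log2-o(1).$$
Iterating this contradicts $J\le C$. Proposition 2.4 follows for $n=3,4$.

### 5.4. Dimensions n ≥ 5

Suppose again that $w$ is unbounded on $B_1\times[s_0,\infty)$. Choose $s_k\to\infty$ and $y_k\in\bar B_1$ with
$$w(y_k,s_k)=\max_{\bar B_1\times[s_0,s_k]}w\to\infty.$$
Then $y_k\to0$. Let $(x_k,t_k)$ be the corresponding points and define $\lambda_k$ by $u(x_k,t_k)=c_n\lambda_k^{-m}$. We have
$$u(x,t)\le c_n\lambda_k^{-m}\Big(\frac{T-t_k}{T-t}\Big)^{m/2}\qquad\big(|x|\le\sqrt{T-t},\ \ T-e^{-s_0}\le t\le t_k\big).\tag{5.8}$$

The frames $(\lambda_k,x_k,t_k)$ are small. The rescaled solutions are at most $c_n$ on compact subsets of $\{t\le0\}$, and equal $c_n$ at the origin. By Lemma 5.1 and parabolic estimates, they converge to $W$. Lemma 5.2 gives, for each large $k$, a curve of bubbles with $\lambda(t_k)=(1+o(1))\lambda_k$.

Let $t_k^-$ be the last time before $t_k$ at which $\lambda(t)=2\lambda_k$ or $T-t=5(T-t_k)$. By (5.8), Lemma 5.2(1) and parabolic estimates,
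$$\sup_{t_k^-\le t\le t_k}\ \sup_{B_{N\lambda(t)}(\xi(t))}|v|\to0\qquad\text{for each fixed }N.\tag{5.9}$$
In particular, these bubbles are $R$-clean for large $k$. Evaluating (5.8) at $\xi(t)$ gives
$$\lambda(t)\ge(1-o(1))\,\lambda_k\sqrt{(T-t)/(T-t_k)}.$$
Since $\sqrt5>2$, we conclude that $\lambda(t_k^-)=2\lambda_k$ and that $\lambda_k/2\le\lambda\le2\lambda_k$ on $[t_k^-,t_k]$. By Lemma 2.3(3), $\int_{t_k^-}^{t_k}d^2\,dt\to0$.

Rescale so that $\lambda_k=1$ and $t_k=0$. Fix $\tau\ge4R^2$; the constants below do not depend on $\tau$. Define
$$F(\lambda,\sigma)=\beta\int_{1/4}^\lambda r^{\beta-1}A(r,\sigma)\,dr,\qquad J=\lambda^\beta Y+F(\lambda,\sigma).$$
Since $n\ge5$, for scales in $[\frac14,2]$ we have
$$\nu(\mathbb R^n)\le C,\qquad\nu\{|x-\xi|>N\}\le C/N,\qquad\int q\,d\nu\le C\sigma^{1/2}.\tag{5.10}$$
In particular, $0\le\partial_\sigma F\le C\sigma^{-3/2}$.

Because $v\ge-1$, (5.9) and (5.10) give $Y\ge\frac12\int v_+\,d\nu-o(1)$, uniformly on $[t_k^-,0]$. Also $F\ge c$ there. Consequently
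$$J\ge c,\qquad H\le CJ.$$

The pointwise bound $\theta v\ge-C|f|$ holds, because $v\ge-2|f|$ everywhere and $h\le2$ where $\theta<0$. With (5.10) it gives
$$\frac Y\sigma\ge-C\sigma^{-3/4}D^{1/2}.$$
Inserting these estimates into (5.5) and using Young's inequality, we obtain
$$\dot J=\lambda^\beta\Big[\dot Y+\beta\frac{\dot\lambda}\lambda(Y+A)\Big]-\partial_\sigma F\ge-C\big(d^2+\sigma^{-3/2}\big)J.$$
Hence
$$J(0)\ge J(t_k^-)\exp\big(-C\tau^{-1/2}-o(1)\big).$$

At the left endpoint, $J(t_k^-)\ge F(2,\tau)-o(1)$. At the right endpoint, $Y(0)\to0$: the local part is controlled by (5.9), and the tails by (2.4) and the fixed Gaussian weight. Letting $k\to\infty$ gives
$$F(1,\tau)\ge e^{-C\tau^{-1/2}}F(2,\tau).$$
Letting $\tau\to\infty$ gives $F(1,\infty)\ge F(2,\infty)$. But for $n\ge5$ the function $F(\cdot,\infty)$ is finite and strictly increasing. This contradiction completes the proof of Proposition 2.4, and hence of Theorem 1.1. ∎

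## References

1. L. Caffarelli, B. Gidas, J. Spruck, *Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth*, Comm. Pure Appl. Math. 42 (1989).
2. C. Collot, F. Merle, P. Raphaël, *Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions*, Comm. Math. Phys. 352 (2017).
3. M. del Pino, C.-C. Lai, M. Musso, J. Wei, Y. Zhou, *New type II finite time blow-up for the energy supercritical heat equation*, arXiv:2006.00716.
4. M. del Pino, M. Musso, J. Wei, *Type II blow-up in the 5-dimensional energy critical heat equation*, Acta Math. Sin. (Engl. Ser.) 35 (2019).
5. M. del Pino, M. Musso, J. Wei, Q. Zhang, Y. Zhou, *Type II finite time blow-up for the three dimensional energy critical heat equation*, arXiv:2002.05765.
6. M. del Pino, M. Musso, J. Wei, Y. Zhou, *Collapsing-tube type II blow-up for the energy-supercritical heat equation*, arXiv:2607.16733.
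7. S. Filippas, M. A. Herrero, J. J. L. Velázquez, *Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity*, Proc. R. Soc. Lond. A 456 (2000).
8. Y. Giga, R. V. Kohn, *Asymptotically self-similar blow-up of semilinear heat equations*, Comm. Pure Appl. Math. 38 (1985).
9. Y. Giga, R. V. Kohn, *Characterizing blowup using similarity variables*, Indiana Univ. Math. J. 36 (1987).
10. Y. Giga, S. Matsui, S. Sasayama, *Blow up rate for semilinear heat equations with subcritical nonlinearity*, Indiana Univ. Math. J. 53 (2004).
11. J. Harada, *A higher speed type II blowup for the five dimensional energy critical heat equation*, Ann. Inst. H. Poincaré C 37 (2020); *A type II blowup for the six dimensional energy critical heat equation*, Ann. PDE 6 (2020).
12. K. Kim, F. Merle, *On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation*, Comm. Pure Appl. Math. (2025).
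13. K. Kim, F. Merle, *Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation*, arXiv:2601.12517.
14. H. Matano, F. Merle, *On nonexistence of type II blowup for a supercritical nonlinear heat equation*, Comm. Pure Appl. Math. 57 (2004).
15. N. Mizoguchi, P. Souplet, *Optimal condition for blow-up of the critical $L^q$ norm for the semilinear heat equation*, Adv. Math. 355 (2019).
16. P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems. II*, Indiana Univ. Math. J. 56 (2007).
17. P. Quittner, P. Souplet, *Oscillatory blow-up and gradient estimates for semilinear heat equations*, arXiv:2608.14257.
18. R. Schweyer, *Type II blow-up for the four dimensional energy critical semi linear heat equation*, J. Funct. Anal. 263 (2012).
19. N. Trudinger, *Remarks concerning the conformal deformation of Riemannian structures on compact manifolds*, Ann. Scuola Norm. Sup. Pisa 22 (1968).
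20. A. Waldron, *Long-time existence for Yang–Mills flow*, Invent. Math. 217 (2019).
21. K. Wang, J. Wei, *Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation*, arXiv:2101.07186.
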